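\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Entropy Rigidity of Quarter-Pinched Geodesic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider geodesic flows of closed $C^\infty$ Riemannian manifolds of dimension at least three with sectional curvatures in $(-4,-1]$. We show that the Liouville measure has maximal entropy if and only if the curvature is constant. This proves Katok's entropy conjecture for all strictly quarter-pinched metrics. We reach the same conclusion when the Liouville measure is the equilibrium state of an arbitrary smooth function, and when the horospherical foliation has the Uniform Bounded Density property.
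\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature and dimension $n+1\geq 3$. Its geodesic flow $\varphi_t$ on $M=T^1N$ is Anosov, with stable and unstable bundles $E^s,E^u$ of rank $n$, and it preserves the Liouville probability $m$. If $\lambda_1,\dots,\lambda_n$ are the positive Lyapunov exponents of $m$, then Pesin's formula and the variational principle give
$$h_m(\varphi_1)=\lambda_1+\dots+\lambda_n\leq h_{top}(\varphi_1).$$
Our question is when equality holds. Katok \cite{Ka} conjectured that it holds only if $N$ is locally symmetric.

This is the model problem for rigidity of volume exponents. For conservative Anosov diffeomorphisms of $\mathbb{T}^3$ with three invariant line bundles, Micena and Tahzibi \cite{MT} and Saghin and Yang \cite{SY} derive a differentiable conjugacy with the linear part from conditions on the exponents of volume. A central step in \cite{MT} is to show that volume has maximal entropy. This property alone only prescribes the determinant of the derivative along $E^u$, and on $\mathbb{T}^3$ it does not imply rigidity \cite[Theorem 1.7]{BKR}. The conjecture says that for geodesic flows the determinant is enough.

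Katok \cite{Ka} proved it for surfaces and for metrics conformal to a locally symmetric one. The case of surfaces was extended to three-dimensional contact flows by Foulon \cite{Fo2}, and to three-dimensional conservative flows by De Simoi, Leguil, Vinhage and Yang \cite{DLVY}. In higher dimension, Flaminio \cite{Fl} proved it along deformations of a hyperbolic metric, and Humbert \cite{Hu} in a neighborhood of real and complex hyperbolic metrics. The other global results that we know need stronger hypotheses. Foulon and Labourie \cite{FL} assume that the horospheres have constant mean curvature. Butler \cite{Bu} treats quarter-pinched metrics with $\lambda_1=\dots=\lambda_n$.

Write $D_t(z)=D\varphi_t|E^u_z$. We call the flow \emph{bunched} if there are $C,\lambda>0$ such that
\begin{equation}\label{bunch}
\|D_t(z)\|\,\|D_t(z)^{-1}\|^2\leq Ce^{-\lambda t}\qquad (z\in M,\ t\geq 0).
\end{equation}
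If the curvatures lie in $[-b^2,-a^2]$, then $\|D_t\|\leq Ce^{bt}$ and $\|D_t^{-1}\|\leq Ce^{-at}$. So the flow is bunched when they lie in $(-4,-1]$. Our main result is the following.

\begin{maintheorem}\label{A}
Suppose that the sectional curvatures of $N$ lie in $(-4,-1]$ or, more generally, that its geodesic flow is bunched. Then $h_m(\varphi_1)=h_{top}(\varphi_1)$ if and only if $N$ has constant curvature. Moreover, if the curvature is not constant, then $m$ is not the equilibrium state of any $C^\infty$ function on $M$.
\end{maintheorem}

We do not assume that the metric is close to a hyperbolic one, or even that $N$ carries a hyperbolic metric. We do not settle the conjecture without bunching.

Theorem \ref{A} rests on a statement about horospheres in which entropy plays no role. The difference between the second fundamental forms of the unstable and stable horospheres normal to $z\in M$ is positive definite on $z^\perp\simeq E^u_z$. Denote its inverse by $S(z)\in\Sym^2E^u_z$. This tensor records the position of $E^s_z$ relative to $E^u_z$. We show that, outside constant curvature, no component of $S$ is smooth along an unstable leaf.

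\begin{maintheorem}\label{B}
Suppose that the flow is bunched and that the curvature is not constant. For every $\eta\in(0,1)$ there is an integer $r$ with the following property. For each ball $W$ in an unstable leaf, with center $z$, there is $C>0$ such that
$$|b(z)|\leq C\,\|\langle b,S\rangle-q\|_{C^0(W)}^{1-\eta}\,\big(\|b\|_{C^r(W)}+\|q\|_{C^r(W)}\big)^{\eta}$$
for all $C^r$ sections $b$ of $(\Sym^2E^u)^*$ over $W$ and all $C^r$ functions $q$ on $W$.
\end{maintheorem}

Here is the idea that connects the two theorems. If $m$ has maximal entropy, then the Jacobian of the unstable holonomy between two stable leaves, in suitable smooth densities, does not involve the slopes of these leaves. However, tilting the target leaf by a matrix $T$ changes that Jacobian by a term $\tr(UT)$, where $U$ is the slope of $E^u$. By Theorem \ref{B}, the stable leaves are irregular enough to test symmetric tilts $T$ one at a time. This makes a component of $U$ too regular, and Theorem \ref{B} for the reversed flow forbids that.

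Measuring the irregularity of an invariant bundle modulo polynomials in linearizing coordinates is the idea behind the templates of Tsujii and Zhang \cite{TZ}. In dimension three, a related interaction between stable and unstable data appears in the expansions of periodic data of \cite{DLVY} and \cite{GLR}. The use of parallel transport along horospheres goes back to Kanai \cite{Kn}. The irreducibility step in the proof of Theorem \ref{B} is a version of an argument of Foulon \cite{Fo1}, which is also used in \cite{Bu}.

Micena and Tahzibi \cite{MT} also obtain rigidity on $\mathbb{T}^3$ from the following strong form of absolute continuity.

\begin{definition}[\cite{MT0}]
A foliation has the Uniform Bounded Density (UBD) property if there is $K>1$ such that, in every foliated box, whatever its size, the conditional measures of $m$ have densities between $K^{-1}$ and $K$ with respect to the normalized volumes of the plaques.
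\end{definition}

Theorem \ref{A} gives a counterpart of their result with leaves of any dimension.

\begin{corollary}\label{cor}
For a bunched geodesic flow the following are equivalent:
\begin{enumerate}
\item $N$ has constant curvature;
\item the unstable foliation has the UBD property;
\item the sum of the positive Lyapunov exponents is the same for all closed geodesics.
\end{enumerate}
\end{corollary}

\section{Preliminaries}

We denote the strong foliations by $\F^s,\F^u$ and the weak ones by $\F^{cs},\F^{cu}$. A family of objects is \emph{uniformly smooth} if it is bounded in $C^r$ for every $r$. The local leaves of these four foliations are uniformly smooth. Every leaf of $\F^u$ is dense, $\F^u$ is absolutely continuous, and $m$ is ergodic. See \cite{FH} for these facts and for the thermodynamic formalism used below.

The contact distribution $E^s\oplus E^u$ is smooth and carries an invariant symplectic form $\omega$. The bundles $E^s$, $E^u$ and the smooth vertical bundle $\mathcal V$ are Lagrangian and pairwise transverse. In particular $E^s$ is dual to $E^u$, and $\|D\varphi_t|E^s_z\|$ is comparable to $\|D_t(z)^{-1}\|$. The flip $z\mapsto -z$ reverses the flow and exchanges $E^s$ and $E^u$.

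The Lagrangian subspaces transverse to $E^u_z$ form an affine space over $\Sym^2E^u_z$, and $D\varphi_t$ acts affinely on these spaces. With the appropriate sign convention,
\begin{equation}\label{S}
S(z)=E^s_z-\mathcal V_z .
\end{equation}
This is the only description of $S$ that we use.

From now on the flow is bunched. Note that \eqref{bunch} implies $\|D_t^{-1}\|\leq Ce^{-\lambda t}$. It remains true, with a smaller $\lambda$, if the exponent $2$ is slightly decreased. By \cite{HP,Ha}, the bundles $E^s$ and $E^u$ are $C^{1+\alpha}$ for some $\alpha>0$, and so are the holonomies of the weak foliations. We also have nonstationary linearizations.

\begin{theorem}[\cite{Sa}, Proposition 4.1]\label{lin}
There are $C^\infty$ diffeomorphisms $\Phi_z:E^u_z\to\F^u(z)$, depending continuously on $z$ in the $C^\infty$ topology on compact sets, such that $\Phi_z(0)=z$, $D\Phi_z(0)=I$ and $\varphi_1\circ\Phi_z=\Phi_{\varphi_1z}\circ D_1(z)$.
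\end{theorem}

The maps $\Phi_{\varphi_tz}^{-1}\varphi_t\Phi_z$, and the maps $\Phi_{z'}^{-1}\Phi_z$ for $z'\in\F^u(z)$, are affine. Indeed, conjugating them by $j$ backward iterates bounds their second derivatives by $C\|D_j\|\|D_j^{-1}\|^2$, which tends to zero. Hence $\varphi_t\Phi_z=\Phi_{\varphi_tz}D_t(z)$ for all real $t$.

We use two kinds of \emph{transport} $E^u_z\to E^u_{z'}$. If $z'=\Phi_z(x)$, the unstable transport is $D\Phi_z(x)$. If $z'\in\F^s(z)$, the stable transport is the derivative at $z$ of the $\F^{cs}$-holonomy from $\F^u(z)$ to $\F^u(z')$. Both commute with the flow. In a local $C^1$ trivialization of $E^u$, both equal $I+O(d(z,z'))$, where $d$ is the distance in the leaf.

We need three more known results.

\begin{theorem}[Journ\'e \cite{Jo}]\label{journe}
A function that is uniformly smooth along two transverse continuous foliations, of complementary dimensions and with uniformly smooth leaves, is $C^\infty$.
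\end{theorem}

\begin{theorem}[Benoist--Foulon--Labourie \cite{BFL}, Besson--Courtois--Gallot \cite{BCG}]\label{bfl}
If $N$ is closed and negatively curved, $\dim N\geq3$, and the bundles $E^s,E^u$ are $C^\infty$, then $N$ is locally symmetric.
\end{theorem}

A locally symmetric space of nonconstant negative curvature has two positive exponents in ratio $2:1$, so it is not bunched. Using the flip, we see that in our setting \emph{the curvature is constant as soon as $E^s$ is $C^\infty$}.

\begin{theorem}[Cartan, see \cite{GQS}]\label{cartan}
A complex Lie subalgebra of $\mathfrak{gl}_n(\mathbb C)$, $n\geq2$, that acts irreducibly on $\mathbb C^n$ and contains a matrix of rank one is conjugate to $\mathfrak{sl}_n$, $\mathfrak{gl}_n$, $\mathfrak{sp}_n$ or $\mathfrak{sp}_n\oplus\mathbb CI$. In particular it acts irreducibly on $\Sym^2\mathbb C^n$.
\end{theorem}

Finally, we translate the hypothesis of Theorem \ref{A} into a property of holonomies. When $m$ has maximal entropy, the function $\vartheta$ below is constant and the measures are those of Margulis.

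\begin{lemma}\label{margulis}
Suppose that $m$ is the equilibrium state of a $C^\infty$ function. Then there are $\vartheta\in C^\infty(M)$ and measures $\mu^s$ on the stable leaves, with uniformly smooth positive densities, with the following property. If $z'\in\F^u(z)$, then the $\F^{cu}$-holonomy from $\F^s(z)$ to $\F^s(\varphi_\tau z')$ has at $z$ the Jacobian
\begin{equation}\label{jac}
J(z,\varphi_\tau z')=\exp\Big(\int_0^\infty\big[\vartheta(\varphi_{-t}z)-\vartheta(\varphi_{-t}z')\big]dt-\int_0^\tau\vartheta(\varphi_tz')\,dt\Big)
\end{equation}
with respect to $\mu^s$. The functions $J(z,\cdot)$ are uniformly smooth on the local leaves of $\F^{cu}$.
\end{lemma}

\begin{proof}
The measure $m$ is the equilibrium state of the H\"older function $-\frac{d}{dt}|_{t=0}\log\det D_t$. Two H\"older functions with the same equilibrium state are cohomologous up to a constant. Since $E^s$ is dual to $E^u$, there are $\vartheta\in C^\infty(M)$ and a continuous function $u$ such that
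$$\log\det(D\varphi_t|E^s_z)+u(\varphi_tz)-u(z)=-\int_0^t\vartheta(\varphi_\tau z)\,d\tau .$$
Subtract these identities for two points of a stable leaf and let $t\to\infty$. All derivatives of $\varphi_t$ along stable leaves decay exponentially, so $u$ is uniformly smooth along $\F^s$.

Let $\mu^s$ be $e^u$ times the leaf volume. The Jacobian of $\varphi_t$ for $\mu^s$ is then $\exp(-\int_0^t\vartheta\circ\varphi_\tau\,d\tau)$. The Jacobian of the holonomy from $\varphi_{-t}z$ to $\varphi_{-t}z'$ tends to $1$, and \eqref{jac} follows. The first integral in \eqref{jac} converges with all its derivatives in $z'$.
\end{proof}

\section{Proof of Theorem A}

In this section we assume Theorem \ref{B}, which is proved independently in the next one. In constant curvature $m$ has maximal entropy, that is, it is the equilibrium state of the zero function. So we suppose that the curvature is not constant and that $m$ is the equilibrium state of a smooth function, and we look for a contradiction.

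\subsection*{A cross section}
Fix a periodic point $p$ and a small smooth cross section containing its local strong stable and unstable manifolds. Choose coordinates $(x,y)\in\R^n\times\R^n$ on it in which these manifolds are $\{x=0\}$ and $\{y=0\}$ respectively, and $\omega_p=\sum dx_i\wedge dy_i$. The return map $f$ along the orbit of $p$ preserves both axes, and
$$Df(0)=\mathrm{diag}\big((A^{\top})^{-1},A\big),$$
where $A$ has spectral radius $\kappa<1$. We use norms for which $A$ and $A^\top$ contract. The variables $x$ and $y$ range over fixed small balls.

The weak stable leaf of $(x,0)$ meets the section in the graph of a function $\gamma_x$ of $y$. The weak unstable leaf of $(0,y)$ meets it in the graph of a function $\sigma_y$ of $x$. These functions are uniformly smooth. Consider the slopes
$$T(x)=D\gamma_x(0),\qquad U(y)=D\sigma_y(0),$$
which are Lipschitz functions of $x$ and $y$.

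Projection along the flow identifies the contact distribution symplectically with the tangent bundle of the section. By \eqref{S}, $T(x)$ is therefore an affine function of $S(x,0)$ with coefficients smooth in $x$. At $x=0$ its linear part is an isomorphism onto the symmetric matrices. Thus Theorem \ref{B} gives, for $r=r(\eta)$,
\begin{equation}\label{rough}
\big|b(0)|_{\mathrm{sym}}\big|\leq C\,\|b(T)-q\|_{C^0}^{1-\eta}\big(\|b\|_{C^r}+\|q\|_{C^r}\big)^\eta .
\end{equation}
Here $b(x)$ is any smooth family of linear functionals on matrices, and $b(0)|_{\mathrm{sym}}$ is the restriction of $b(0)$ to the symmetric ones. Complex values are allowed, by taking real and imaginary parts. By the flip, \eqref{rough} also holds with $U$ in place of $T$.

Let $\varrho(y)\,dy$ be the measure $\mu^s$ on $\{x=0\}$. For a smooth function $\chi$ supported in a fixed smaller $y$-ball, put
$$G_\chi(y,X)=\chi(\sigma_y(X))\,J\big((0,y),(X,\sigma_y(X))\big)\,\varrho(y).$$
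This function is continuous in $y$ and smooth in $X$, and $|\partial_X^jG_\chi|\leq C_j\|\chi\|_{C^j}$. For a continuous function $\zeta(y)$ with values in $\R^n$, put
$$L_\chi(\zeta)=\int\partial_XG_\chi(y,0)\,\zeta(y)\,dy .$$
For a smooth scalar function $h$, the product rule gives
\begin{equation}\label{comm}
L_{h\chi}(\zeta)-L_\chi(h\zeta)=\int\chi\,\varrho\;dh(U\zeta)\,dy .
\end{equation}
Let $X(x,y)$ be the first coordinate of the intersection point of the graphs of $\gamma_x$ and $\sigma_y$.

\medskip
\textit{Claim 1: There is a uniformly smooth family of functions $\varrho_x$ such that, for all $\chi$,}
\begin{equation}\label{claim1}
\int G_\chi\big(y,X(x,y)\big)\,dy=\int\chi(y)\,\varrho_x(y)\,dy .
\end{equation}

The local stable leaf of $(x,0)$ is parametrized by $y\mapsto\varphi_{\tau(y)}(\gamma_x(y),y)$, where $\tau$ is uniformly smooth. Let $\varrho_x(y)$ be the density of $\mu^s$ in this parametrization, multiplied by $\exp\int_0^{\tau(y)}\vartheta(\varphi_t(\gamma_x(y),y))\,dt$. By \eqref{jac}, the identity \eqref{claim1} is the change of variables formula for the holonomy from $\F^s(p)$ to this leaf.

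\subsection*{Long orbit segments}
Let $\ell$ be a large integer and $\delta=\kappa^\ell$. We write $Q\preceq\delta^s$ if for every $\eta>0$ we have $|Q|\leq C_\eta\delta^{s-\eta}$, with $C_\eta$ independent of $\ell$, of $x,y$ and of the frequency $k$ introduced below. A statement about $C^r$ norms is meant for each fixed $r$.

There are smooth maps $a,c$, depending on $\ell$, such that
$$f^\ell\big(a(x,y),y\big)=\big(x,c(x,y)\big),$$
with all intermediate iterates near $p$. They satisfy
\begin{equation}\label{cross}
a(0,y)=0,\qquad c(x,0)=0,\qquad \|a\|_{C^r}+\|c\|_{C^r}\preceq\delta .
\end{equation}
To see this, solve the equation $f(x_j,y_j)=(x_{j+1},y_{j+1})$ for $(x_j,y_{j+1})$. The orbit segment with $y_0=y$ and $x_\ell=x$ becomes the fixed point of a contraction on sequences with the supremum norm. The rate and the derivatives of this contraction are bounded independently of $\ell$, so $a$ and $c$ are uniformly smooth. Given a neighborhood of $p$, all but a bounded number of points of the segment lie in it. Since the axes are invariant, $|a|+|c|\leq C\kappa_1^\ell$ for each $\kappa_1>\kappa$. Interpolation between $C^0$ and high $C^r$ norms gives \eqref{cross}.

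Put $a_1(y)=\partial_xa(0,y)$ and $c_0(y)=c(0,y)$. Then
\begin{equation}\label{origin}
a_1(0)=(A^\ell)^\top,\qquad Dc_0(0)=A^\ell .
\end{equation}
Fix $\beta=1/(10n)$ and $\varepsilon=\beta/(2r_0)$, where $r_0\geq1$ is the value of $r$ in \eqref{rough} for $\eta=1/2$. We call a family of test functions \emph{admissible} if it has the form
$$\chi(y)=\psi_\ell(y)e^{ik\cdot y},\qquad\|\psi_\ell\|_{C^r}\preceq1,\qquad\delta^{-\varepsilon}\leq|k|\leq2\delta^{-\beta}.$$
For such a family $\partial_X^jG_\chi\preceq\delta^{-j/10}$. Repeated integration by parts shows that the right side of \eqref{claim1} is $\preceq\delta^3$.

\medskip
\textit{Claim 2: For admissible $\chi$, uniformly over vectors $v$ and symmetric matrices $B$ of norm at most one,}
$$L_\chi(a_1v)\preceq\delta^{19/10},\qquad L_\chi(a_1Bc_0)\preceq\delta^{14/5}.$$

Consider the graph of $\gamma_{a(x,0)}$, which $f^\ell$ maps into the graph of $\gamma_x$. We have $\gamma_{a(x,0)}(y)=a(x',y)$, where $x'$ solves $x'=\gamma_x(c(x',y))$. By \eqref{cross} and Taylor's formula, $x'-x-T(x)c(x,y)\preceq\delta^2$. Therefore
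\begin{equation}\label{leaf}
\gamma_{a(x,0)}(y)-a(x,y)-e_x(y)\preceq\delta^3,
\end{equation}
where
$$e_x(y)=\partial_xa(x,y)\,T(x)\,c(x,y),\qquad\|e_x\|_{C^1}\preceq\delta^2 .$$

Let $X_0(x,y)$ be the solution of $X_0=a(x,\sigma_y(X_0))$. It is smooth in $x$, with $\|X_0(\cdot,y)\|_{C^r}\preceq\delta$. Since $a(0,\cdot)=0$, we have $X_0(0,y)=0$ and $\partial_xX_0(0,y)=a_1(y)$. The true intersection $X=X(a(x,0),y)$ solves $X=\gamma_{a(x,0)}(\sigma_y(X))$, and $\sigma_y(X)-y\preceq\delta$. Subtracting the two equations and using \eqref{leaf}, we get
$$X-X_0(x,y)-e_x(y)\preceq\delta^3 .$$
Insert this in \eqref{claim1}, taken at the point $a(x,0)$. Since $\partial_X^2G_\chi\preceq\delta^{-1/5}$, Taylor's formula gives
\begin{equation}\label{key}
q(x)+L_\chi(e_x)\preceq\delta^{14/5},\qquad\text{where } q(x)=\int G_\chi\big(y,X_0(x,y)\big)\,dy .
\end{equation}

In the chain rule for $q$, each derivative of $G_\chi$ costs $\delta^{-1/10}$ and comes with a derivative of $X_0$. Hence $\|q\|_{C^r}\preceq1$. As $L_\chi(e_x)\preceq\delta^{19/10}$, the estimate \eqref{key} gives $\|q\|_{C^0}\preceq\delta^{19/10}$. By interpolation,
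$$L_\chi(a_1v)=Dq(0)v\preceq\delta^{19/10}.$$

Next, $L_\chi(e_x)=b(x)(T(x))$, where
$$b(x)(B)=L_\chi\big(\partial_xa(x,\cdot)\,B\,c(x,\cdot)\big).$$
The family $b$ is smooth in $x$ and $\|b\|_{C^r}\preceq1$. Applying \eqref{rough} to \eqref{key}, with $\eta$ arbitrarily small, we obtain $b(0)|_{\mathrm{sym}}\preceq\delta^{14/5}$. This is the second estimate of the claim.

\subsection*{The contradiction}
Choose a unit vector $w$ such that $v=\delta^{-1}(A^\ell)^\top w$ has norm at least $1$, and let $B=ww^\top$. Fix a smooth cutoff function $\psi$ with $\psi(0)=1$, and set
$$F(y)=\delta^{-2}\,\psi(y)\,\varrho(y)\,\tr\big(Dc_0(y)\,U(y)\,a_1(y)\,B\big).$$
Then $F=\tilde b(U)$ for a smooth family of functionals with $\|\tilde b\|_{C^r}\preceq1$. By \eqref{origin}, $\tilde b(0)$ is the functional $P\mapsto\varrho(0)\,v^\top Pv$. So $\tilde b(0)|_{\mathrm{sym}}$ is bounded away from zero as $\ell\to\infty$.

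\medskip
\textit{Claim 3: There is a smooth function $\tilde q$ with $\|F-\tilde q\|_{C^0}\preceq\delta^\beta$ and $\|\tilde q\|_{C^{r_0}}\preceq\delta^{-\beta/2}$.}

\medskip
Let $\chi=\psi e^{ik\cdot y}$ with $\delta^{-\varepsilon}\leq|k|\leq2\delta^{-\beta}$. Denote by $c_{0,j}$ the components of $c_0$ and by $B_j$ the columns of $B$. Summing \eqref{comm} over $j$, we get
$$\delta^2\int F(y)e^{ik\cdot y}\,dy=\sum_{j=1}^nL_{c_{0,j}\chi}(a_1B_j)-L_\chi(a_1Bc_0).$$
Both $\chi$ and $\delta^{-1}c_{0,j}\chi$ are admissible. By Claim 2, $\widehat F(k)\preceq\delta^{4/5}$ in this range of frequencies.

Take a Schwartz function $\phi$ whose Fourier transform equals $1$ on $\{|k|\leq1\}$ and $0$ on $\{|k|\geq2\}$. Let $\phi_K(y)=K^n\phi(Ky)$ and $\tilde q=F*\phi_{\delta^{-\varepsilon}}$. Then $\|\tilde q\|_{C^{r_0}}\preceq\delta^{-r_0\varepsilon}=\delta^{-\beta/2}$. By Fourier inversion,
$$F*\phi_{\delta^{-\beta}}-\tilde q\preceq\delta^{4/5-n\beta}=\delta^{7/10}.$$
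The Lipschitz constant of $F$ is $\preceq1$, so $F-F*\phi_{\delta^{-\beta}}\preceq\delta^\beta$. The claim follows.

\medskip
Now apply \eqref{rough} to $U$, with $\eta=1/2$. We obtain
$$\tilde b(0)|_{\mathrm{sym}}\preceq\delta^{\beta/2}\delta^{-\beta/4}=\delta^{\beta/4},$$
which tends to zero as $\ell\to\infty$. This contradiction proves Theorem \ref{A}. \qed

\section{Proof of Theorem B}

We show that the smooth components of $S$ form a subbundle invariant under both transports. Then we show that $E^s$ is smooth unless this subbundle is zero.

Given a section $F$ of $\Sym^2E^u$, let $F_z:E^u_z\to\Sym^2E^u_z$ be its pullback, as a tensor field, by $\Phi_z$. A polynomial map of degree at most $3$ will be called a \emph{cubic}.

\begin{lemma}\label{template}
There are maps $s_z:E^u_z\to\Sym^2E^u_z$, with $s_z(x)$ continuous in $(z,x)$, such that:
\begin{enumerate}
\item the maps $S_z-s_z$ are uniformly smooth on bounded sets;
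\item if $\Psi:E^u_z\to E^u_{z'}$ is $D_t(z)$, with $z'=\varphi_tz$, or $\Phi_{z'}^{-1}\Phi_z$, with $z'\in\F^u(z)$, then $s_{z'}-\Psi_*s_z$ is a cubic.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{S}, the section $K_t=S-(\varphi_t)_*S$ equals $(\varphi_t)_*\mathcal V-\mathcal V$. It is uniformly smooth along $\F^u$ for $t\in[0,1]$, and $K_{t+\tau}=K_t+(\varphi_t)_*K_\tau$. In the charts $\Phi$, the map $\varphi_t$ is the linear map $D=D_t(\varphi_{-t}z)$. So for $r\geq4$ and $\tau\in[0,1]$, the $r$-th derivative of $((\varphi_t)_*K_\tau)_z$ on a bounded set is at most
$$C_r\|D\|^2\|D^{-1}\|^r\leq C_r'e^{-2\lambda t}.$$
Hence $(K_t)_z$, minus its Taylor polynomial of degree $3$ at $0$, converges in $C^\infty$ on bounded sets as $t\to\infty$, uniformly in $z$. Define $S_z-s_z$ to be the limit. Modulo cubics, $s_z$ is the limit of $((\varphi_t)_*S)_z$. This gives (2), because the maps $\Psi$ are affine.
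\end{proof}

For $k\geq0$, let $R_k(z)$ be the space of polynomial maps $b:E^u_z\to(\Sym^2E^u_z)^*$ of degree at most $k$ such that $\langle b,s_z\rangle$ is a polynomial of degree at most $k+3$. Put
$$R(z)=R_0(z)\subset(\Sym^2E^u_z)^*.$$
The spaces $R_k(z)$ are carried to one another by the maps $\Psi$ of Lemma \ref{template}, and the set of pairs $(z,b)$ with $b\in R_k(z)$ is closed. So $\dim R_k(z)$ is upper semicontinuous and constant on unstable leaves. These leaves are dense. Hence the dimension is constant and $R_k$ is a continuous bundle.

The group $\GL_n(\R)$ acts on the Grassmannians of $(\Sym^2\R^n)^*$, and its orbits are locally closed submanifolds \cite[Chapter 3]{Zi}. A subspace of $(\Sym^2E^u_z)^*$ determines one of these orbits, which we call its \emph{type}.

\begin{lemma}\label{constant}
Every $b\in R_k(z)$ takes its values in $R(z)$.
\end{lemma}

\begin{proof}
By continuity it suffices to prove this for almost every $z$. Let $Q(z)=\{b(0):b\in R_k(z)\}$. This is a measurable flow-invariant family of subspaces. Since $m$ is ergodic and orbits are locally closed, $Q(z)$ has the same type $\mathcal O$ for almost every $z$ \cite[Section 2.1]{Zi}.

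The unstable transport identifies $Q(\Phi_z(x))$ with $Q_x=\{b(x):b\in R_k(z)\}$. The map $x\mapsto Q_x$ is smooth on the Zariski open set where $\dim Q_x$ is maximal. By absolute continuity, for almost every $z$ both $Q_0$ and almost every $Q_x$ have type $\mathcal O$. For such $z$, the map is smooth near $0$ and takes values in $\mathcal O$ there, since $\mathcal O$ is open in its closure. Its derivative at $0$ is a linear map
$$Q'(z):E^u_z\to\End(E^u_z)/\mathfrak q_z,$$
where $\mathfrak q_z$ is the Lie algebra of the stabilizer of $Q(z)$. This tensor is flow invariant. Using the quotient norm, we get
$$\|Q'(\varphi_tz)\|\leq\|D_t(z)\|\,\|D_t(z)^{-1}\|^2\,\|Q'(z)\|\longrightarrow0 .$$
By Poincar\'e recurrence, $Q'=0$ almost everywhere. So for almost every $z$ the space $Q_x$ is constant near $0$. Every polynomial $b\in R_k(z)$ then takes all its values in $Q(z)$.

It remains to show that $Q(z)\subset R(z)$. Choose $b_i\in R_k(z)$ whose values at $0$ form a basis of $Q(z)$. Any $B\in Q(z)$ is a combination of the $b_i(x)$ with coefficients that are rational in $x$ and regular at $0$. Thus $\langle B,s_z\rangle$ is a rational function, regular at $0$. Its fourth derivative at $0$ defines a measurable flow-invariant tensor in $Q(z)^*\otimes\Sym^4(E^u_z)^*$. The flow multiplies its norm by at most $\|D_t\|^2\|D_t^{-1}\|^4$, so it vanishes almost everywhere. For almost every $z$, the rational function $\langle B,s_z\rangle$ therefore has zero fourth derivative at almost every point. It is a cubic, and $B\in R(z)$.
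\end{proof}

\begin{lemma}\label{quant}
Given $\eta\in(0,1)$ there is $r$ with the following property. For each $\rho>0$ there is $C$ such that, for all $z\in M$ and all $C^r$ maps $b,q$ on the ball of radius $\rho$ in $E^u_z$,
$$\dist\big(b(0),R(z)\big)\leq C\,\|\langle b,S_z\rangle-q\|_{C^0}^{1-\eta}\big(\|b\|_{C^r}+\|q\|_{C^r}\big)^\eta .$$
\end{lemma}

\begin{proof}
We first treat polynomials. For each $k$ there are $\rho_k$ and $C_k$ such that
\begin{equation}\label{poly}
\dist\big(b,R_k(z)\big)\leq C_k\sup_{|x|\leq\rho_k}|\langle b,s_z\rangle-q|
\end{equation}
for all $z$ and all polynomials $b,q$ of degree at most $k$. Otherwise there are points $z_j$, unit vectors $b_j$ orthogonal to $R_k(z_j)$ and polynomials $q_j$ with $|\langle b_j,s_{z_j}\rangle-q_j|\leq1/j$ on the ball of radius $j$. The $q_j$ are bounded. Since $R_k$ is continuous, a subsequence yields a unit vector that belongs to some $R_k(z)$ and is orthogonal to it, which is absurd.

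Fix $\Lambda>0$ with $\|D_t\|\leq Ce^{\Lambda t}$, and let $r=k+1\geq2\Lambda/(\lambda\eta)$. By Lemma \ref{template} we may replace $S_z$ with $s_z$. By homogeneity we may assume that $\|b\|_{C^r}+\|q\|_{C^r}\leq1$. Suppose that $|\langle b,s_z\rangle-q|\leq\delta$. We need only consider small $\delta>0$. Define $t$ by $e^{2\Lambda t}=\delta^{-\eta}$, so that $e^{-r\lambda t}\leq\delta$.

Let $b_k,q_k$ be the Taylor polynomials of degree $k$ of $b,q$ at $0$. The preimage under $D_t(z)$ of the ball of radius $\rho_k$ lies within distance $Ce^{-\lambda t}$ of $0$. On this preimage we have $|\langle b_k,s_z\rangle-q_k|\leq C\delta$.

Push forward by $D_t(z)$, and let $\hat b$ be the image of $b_k$. By Lemma \ref{template}, $\langle\hat b,s_{\varphi_tz}\rangle$ is within $C\delta$ of a polynomial of degree at most $k+3$ on the ball of radius $\rho_k$. The proof of \eqref{poly} applies equally to polynomials $q$ of degree at most $k+3$, and we choose $\rho_k,C_k$ accordingly. Together with Lemma \ref{constant}, it gives $\dist(\hat b(0),R(\varphi_tz))\leq C\delta$. Pulling back, we get
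$$\dist\big(b(0),R(z)\big)\leq C\|D_t(z)\|^2\delta\leq C\delta^{1-\eta}.\qedhere$$
\end{proof}

\begin{lemma}\label{biinv}
All the spaces $R(z)$ have the same type, and $R$ is invariant under the flow and under both transports.
\end{lemma}

\begin{proof}
We already know the invariance under the flow and the unstable transport. Since $R$ is continuous and unstable leaves are dense, any two of the types that occur lie in the closure of each other. Being locally closed orbits, they coincide.

Next we show that $R$ is H\"older with every exponent $1-\eta<1$. Let $z,z'$ be at a small distance $\delta$, and work in a smooth chart of $M$. As $E^u$ is Lipschitz, the local unstable leaves of $z$ and $z'$ are uniformly smooth graphs at $C^0$ distance $O(\delta)$. So there is a uniformly smooth map $j$ from a ball of fixed radius in $\F^u(z)$ to $\F^u(z')$, with $j(z)=z'$, that moves points by $O(\delta)$.

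Extend a unit vector of $R(z')$ by unstable transport to a section $b'$ over $\F^u(z')$. By the definition of $R$ and Lemma \ref{template}, the function $\langle b',S\rangle$ is uniformly smooth near $z'$. Let $q=\langle b',S\rangle\circ j$. Let $b(w)$ be the pullback of $b'(jw)$ by the orthogonal projection $E^u_w\to E^u_{jw}$. Then $b$ and $q$ are uniformly smooth. Since $S$ is Lipschitz on $M$, we have $|\langle b,S\rangle-q|\leq C\delta$. Lemma \ref{quant} gives $\dist(b(z),R(z))\leq C\delta^{1-\eta}$, which is the H\"older estimate.

Now let $z'$ lie in the local stable leaf of $z$, and let $H_t:E^u_{\varphi_tz}\to E^u_{\varphi_tz'}$ be the stable transport. The distance from $\varphi_tz$ to $\varphi_tz'$ is at most $C\|D_t(z)^{-1}\|$, by Theorem \ref{lin} and the flip. So the subspaces $R(\varphi_tz)$ and $H_t^{-1}R(\varphi_tz')$ are within $C\|D_t(z)^{-1}\|^{1-\eta}$ of each other. In orthonormal frames they stay in a compact subset of a single orbit, and the orbit map is a submersion. Hence, for large $t$, some $g_t\in\GL(E^u_{\varphi_tz})$ carries the first to the second and satisfies
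$$\|g_t-I\|\leq C\|D_t(z)^{-1}\|^{1-\eta}.$$
Then $D_t(z)^{-1}g_tD_t(z)$ carries $R(z)$ to $H_0^{-1}R(z')$. Its distance from $I$ is at most $C\|D_t(z)\|\|D_t(z)^{-1}\|^{2-\eta}$, which tends to zero if $\eta$ is small. Thus $H_0R(z)=R(z')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{quant} we must show that $R=0$. Suppose that $R\neq0$. We prove that $E^s$ is $C^\infty$, so that the curvature is constant by Theorem \ref{bfl}.

If $R=(\Sym^2E^u)^*$, then the $s_z$ form a continuous family of cubics. So $S$, and with it $E^s$, is uniformly smooth along $\F^u$. The bundle $E^s$ is always uniformly smooth along $\F^{cs}$, and Theorem \ref{journe} shows that it is $C^\infty$.

Assume now that $R$ is a proper subbundle. Fix a subspace $R^\circ\subset(\Sym^2\R^n)^*$ of its type. Let $H$ be the identity component of the stabilizer of $R^\circ$ in $\GL_n(\R)$, and let $\mathfrak h$ be its Lie algebra. Lift everything to $T^1\widetilde N$, which is simply connected because $n\geq2$. The frames $\R^n\to E^u_z$ that carry $R^\circ$ to $R(z)$ form a continuous principal bundle. Fix one of its connected components. It is a principal $H$-bundle, and we call its elements \emph{adapted} frames. By Lemma \ref{biinv} and continuity along leaves and orbits, the flow and both transports preserve adapted frames.

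Denote by $z^+$ and $z^-$ the endpoints of the geodesic of $z$ in the sphere $\partial\widetilde N$. An adapted frame at $z$, followed by $\Phi_z$ and by $w\mapsto w^+$, gives a homeomorphism
$$\Pi_z:\R^n\to\partial\widetilde N\setminus\{z^-\}.$$
A transition map $\Theta=\Pi_{z'}^{-1}\Pi_z$ is an $\F^{cs}$-holonomy read in the charts $\Phi$. It is therefore $C^{1+\alpha}$. Its derivative at any point is a product of transports and of a map $D_t$, written in adapted frames. Hence
\begin{equation}\label{inclusion}
D\Theta(x)\in H\quad\text{for every $x$ in the domain of $\Theta$.}
\end{equation}

\medskip
\textit{Claim 1: $H$ acts irreducibly on $\R^n$.}

\medskip
Suppose that $V$ is an invariant subspace of dimension $d$, with $0<d<n$. Then $\Sigma=\Pi_z(V)\cup\{z^-\}$ is a topological $d$-sphere and a proper subset of $\partial\widetilde N$. Choose $z'$ with $(z')^-\notin\Sigma$. The transition map $\Theta$ is defined on all of $V$. By \eqref{inclusion} it maps $V$ into a translate of $V$. By continuity, $\Pi_{z'}^{-1}$ embeds $\Sigma$ in this translate. But a $d$-sphere does not embed in $\R^d$.

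\medskip
\textit{Claim 2: $\mathfrak h$ contains no matrix of rank one.}

\medskip
Suppose that it does. Then no complex structure on $\R^n$ commutes with $\mathfrak h$, since a complex linear map has even real rank. By Claim 1, $\mathfrak h\otimes\mathbb C$ acts irreducibly on $\mathbb C^n$. By Theorem \ref{cartan} it acts irreducibly on $\Sym^2\mathbb C^n$ and on its dual. This is impossible, since it preserves $R^\circ\otimes\mathbb C$.

\medskip
\textit{Claim 3: The local $\F^{cs}$-holonomies between unstable leaves are uniformly smooth.}

\medskip
Read in the charts above, they have uniformly bounded $C^{1+\alpha}$ norms, and so do their inverses. Near a given point $x_0$ we may compose $\Theta$ with a bounded element of $H$ and assume that $D\Theta(x_0)=I$.

Near $I$, the group $H$ is the zero set of a smooth map $\mathcal E$ with values in $\mathfrak h^\perp\subset\End(\R^n)$, whose derivative at $I$ is the orthogonal projection onto $\mathfrak h^\perp$. By Claim 2 and compactness, there is $\nu>0$ such that
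$$\big\langle D\mathcal E(P)(vw^\top),vw^\top\big\rangle\geq\nu\,|v|^2|w|^2$$
for all $P$ near $I$ and all $v,w\in\R^n$. By \eqref{inclusion}, on a ball of uniform size around $x_0$ the map $\Theta$ is a weak solution of
$$\operatorname{div}\mathcal E(D\Theta)=0 .$$
The inequality above is the Legendre--Hadamard ellipticity condition for this system. The difference quotients of $\Theta$ thus solve linear elliptic systems in divergence form, with coefficients bounded in $C^\alpha$. The interior Schauder estimates \cite[Chapter 5]{GM} bound them in $C^{1+\alpha}$, so $\Theta$ is bounded in $C^{2+\alpha}$. Repeating the argument bounds all its derivatives, and the claim is proved.

\medskip
Consider the local projection along $\F^{cs}$ onto an unstable plaque. It is constant along $\F^{cs}$ and, by Claim 3, uniformly smooth along $\F^u$. By Theorem \ref{journe} it is a $C^\infty$ submersion. So $\F^{cs}$ is a $C^\infty$ foliation. Its tangent bundle meets the contact distribution transversally in $E^s$, which is therefore $C^\infty$.
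\end{proof}

\begin{remark}
The proof of Theorem \ref{A} uses bunching only through Theorem \ref{B} and the Lipschitz continuity of $U$, and H\"older continuity would serve for the latter. Bunching is essential in our proof of Theorem \ref{B}, whose conclusion fails for complex hyperbolic manifolds.
\end{remark}

\section{Disintegration with Uniform Bounded Density}

We now deduce Corollary \ref{cor}. The passage from bounded densities to constant Jacobian exponents is the argument of \cite[Section 4]{MT}.

\begin{proof}[Proof of Corollary \ref{cor}]
In any foliated box, the conditional measures of $m$ along $\F^u$ have densities $\rho$ satisfying
$$\frac{\rho(z')}{\rho(z)}=\Delta(z,z'):=\lim_{t\to\infty}\frac{\det D_{-t}(z')}{\det D_{-t}(z)} .$$
In constant curvature $\Delta=1$, so (1) implies (2).

Assume (2). Any two points of an unstable leaf lie in one plaque of some foliated box, and $\Delta$ is continuous on each box. Hence $K^{-2}\leq\Delta(z,z')\leq K^2$ whenever $z'\in\F^u(z)$. It follows that
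$$\frac{\det D_t(z')}{\det D_t(z)}=\frac{\Delta(z,z')}{\Delta(\varphi_tz,\varphi_tz')}\in[K^{-4},K^4].$$
Since $\F^u(z)$ is dense, the left side satisfies the same bounds for all $z,z'\in M$ and all $t$. Taking $z$ and $z'$ periodic and letting $t\to\infty$, we get (3).

Assume (3). By the Liv\v{s}ic theorem, $\frac{d}{dt}|_{t=0}\log\det D_t$ is cohomologous to a constant. So $m$ is the measure of maximal entropy, and Theorem \ref{A} gives (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFL} Y. Benoist, P. Foulon and F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992).

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem{BKR} J. Bochi, A. Katok and F. Rodriguez Hertz, \emph{Flexibility of Lyapunov exponents}, Ergodic Theory Dynam. Systems 42 (2022).

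\bibitem{Bu} C. Butler, \emph{Rigidity of equality of Lyapunov exponents for geodesic flows}, J. Differential Geom. 109 (2018).

\bibitem{DLVY} J. De Simoi, M. Leguil, K. Vinhage and Y. Yang, \emph{Entropy rigidity for 3D conservative Anosov flows and dispersing billiards}, Geom. Funct. Anal. 30 (2020).

\bibitem{FH} T. Fisher and B. Hasselblatt, \emph{Hyperbolic flows}, European Mathematical Society, 2019.

\bibitem{Fl} L. Flaminio, \emph{Local entropy rigidity for hyperbolic manifolds}, Comm. Anal. Geom. 3 (1995).

\bibitem{Fo1} P. Foulon, \emph{Feuilletages des sph\`eres et dynamiques Nord-Sud}, C. R. Acad. Sci. Paris 318 (1994).

\bibitem{Fo2} P. Foulon, \emph{Entropy rigidity of Anosov flows in dimension three}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem{FL} P. Foulon and F. Labourie, \emph{Sur les vari\'et\'es compactes asymptotiquement harmoniques}, Invent. Math. 109 (1992).

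\bibitem{GM} M. Giaquinta and L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, 2012.

\bibitem{GLR} A. Gogolev, M. Leguil and F. Rodriguez Hertz, \emph{Smooth rigidity for 3-dimensional dissipative Anosov flows}, preprint.

\bibitem{GQS} V. Guillemin, D. Quillen and S. Sternberg, \emph{The classification of the irreducible complex algebras of infinite type}, J. Analyse Math. 18 (1967).

\bibitem{Ha} B. Hasselblatt, \emph{Regularity of the Anosov splitting and of horospheric foliations}, Ergodic Theory Dynam. Systems 14 (1994).

\bibitem{HP} M. Hirsch and C. Pugh, \emph{Smoothness of horocycle foliations}, J. Differential Geom. 10 (1975).

\bibitem{Hu} T. Humbert, \emph{Katok's entropy conjecture near real and complex hyperbolic metrics}, preprint, 2024.

\bibitem{Jo} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

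\bibitem{Kn} M. Kanai, \emph{Geodesic flows of negatively curved manifolds with smooth stable and unstable foliations}, Ergodic Theory Dynam. Systems 8 (1988).

\bibitem{Ka} A. Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem{MT0} F. Micena and A. Tahzibi, \emph{Regularity of foliations and Lyapunov exponents of partially hyperbolic dynamics on 3-torus}, Nonlinearity 26 (2013).

\bibitem{MT} F. Micena and A. Tahzibi, \emph{A note on rigidity of Anosov diffeomorphisms of the three torus}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem{Sa} V. Sadovskaya, \emph{On uniformly quasiconformal Anosov systems}, Math. Res. Lett. 12 (2005).

\bibitem{SY} R. Saghin and J. Yang, \emph{Lyapunov exponents and rigidity of Anosov automorphisms and skew products}, Adv. Math. 355 (2019).

\bibitem{TZ} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).

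\bibitem{Zi} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
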